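\documentclass[english]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\mm}{\mathfrak{m}}

\begin{document}
\title{GLOBAL REGULARITY FOR THE ELECTRON--ION LANDAU SYSTEM WITH COULOMB POTENTIAL AT SMALL MASS RATIO}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the space homogeneous Landau system for electrons and ions with Coulomb interaction in dimension 3. For arbitrary smooth, rapidly decaying data, with no assumption of symmetry or of closeness to equilibrium, we prove that the solution is smooth for all time once the electron to ion mass ratio is small enough. The threshold depends only on the Fisher information and on one moment of the data. We also prove that the two temperatures follow the Landau--Spitzer relaxation law, uniformly in time. For every mass ratio we obtain a Serrin type criterion which involves only the heavy species.
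\end{abstract}

\section{Introduction}

Our aim is to rule out blow-up in a space homogeneous hydrogen plasma. Let the electrons have mass $1$ and the ions mass $\eps^{-2}$, where $0<\eps\le1$. Their velocity distributions $f$ and $g$ solve
\begin{equation}\label{sys}
\begin{aligned}
\partial_tf&=Q(f)+\nabla\cdot\big(A[g]\nabla f-\eps^2b[g]f\big),\\
\partial_tg&=\eps^4Q(g)+\nabla\cdot\big(\eps^4A[f]\nabla g-\eps^2b[f]g\big),
\end{aligned}
\end{equation}
where $Q(h)=\nabla\cdot(A[h]\nabla h-b[h]h)$, $A[h]=a\star h$, $b[h]=b\star h$, and
\[
a(z)=\frac1{|z|}\Big(\mathrm{Id}-\frac{z\otimes z}{|z|^2}\Big),\qquad b(z)=\nabla\cdot a(z)=-\frac{2z}{|z|^3},\qquad \nabla\cdot b=-8\pi\delta_0 .
\]
At comparable temperatures the ions are slower than the electrons by a factor $\eps$. We therefore prescribe the ions through the density $G$ defined by $g(w)=\eps^{-3}G(w/\eps)$.

For a single species, $\partial_tf=Q(f)$, Villani \cite{Vil} constructed global weak solutions and Desvillettes \cite{Des} showed that the entropy production controls a weighted Fisher information. Regularity was then obtained under integrability conditions of Serrin type, globally by Silvestre \cite{Sil} and locally by Ben Porat \cite{BP}. Guillen and Silvestre \cite{GS} removed these conditions by proving that the Fisher information decreases. Their estimate was made coercive in \cite{Ji,DGGL,Xu}.

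The proof in \cite{GS} uses the symmetry between the two colliding particles, which is lost when they belong to different species. Junn\'e, Winter and Yolda\c s \cite{JWY} and Zhu \cite{Zhu} showed that a mass-weighted Fisher information still decreases for a class of kernels. For the power laws $|z|^{\gamma+2}$ the range in \cite{JWY} is $\gamma\ge-\sqrt8$, which misses the Coulomb value $\gamma=-3$. The paper \cite{JWY} also treats a limiting model with one infinite mass. There the Fisher information can increase, and a spherical Fisher information is used in its place. For several species near equilibrium see \cite{GZ}, and for the small electron mass asymptotics see \cite{DL,BGNS,FG}. We know of no published large data regularity theorem for \eqref{sys}.

Theorem \ref{main} below provides one in the regime $\eps\ll1$. This regime is not a small perturbation of two uncoupled equations. As $\eps\to0$ the coupling term in the first equation tends to the Lorentz operator $|v|^{-3}\Delta_{\mathbb S^2}f$, which is of leading order and singular. Moreover the coupling changes the ions by an amount of order one over times of order $\eps^{-2}$. Theorem \ref{spitzer} shows that this change is governed by the law of Landau \cite{Lan} and Spitzer \cite{Spi}. Our threshold on $\eps$ depends on the size of the data, and we do not compute its value. Whether \eqref{sys} is globally regular for a fixed $\eps$ and \emph{all} data is not settled here.

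We use no monotonicity formula for the coupled system. The proof has three steps.

1. While the ions are regular, their collisions with the electrons produce electron Fisher information at a rate of about $\eps^{-2}$ times the entropy production (lemma \ref{linear}). This loss is large, but it is integrable in time.

2. The ions feel the electrons at the rate $\eps^2$, through a norm which interpolates between the entropy production and the dissipation of Fisher information (lemma \ref{interp}). They therefore see only the power $4/5$ of the loss $\eps^{-2}$, and they stay regular.

3. Both steps need bounds on the moments of $G$ which are almost uniform in $\eps$ and hold for all time. Such bounds follow because the force exerted by the electrons is confining, up to an error controlled by the entropy production (proposition \ref{unif}).

For one species, entropy and a first order norm were played against each other in \cite{DHJ}. The combination of slowly growing moments with entropy decay comes from \cite{TV,CDH}.

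\section{Preliminaries and Main Results}

\subsection{General Notations}

We write $\jb v=(1+|v|^2)^{1/2}$ and $\|h\|_{H^\sigma_m}=\|\jb v^mh\|_{H^\sigma}$, with $L^2_m=H^0_m$. The Schwartz class is denoted by $\mathcal S$. For a density $h$ we put
\[
M_s(h)=\int\jb v^sh,\qquad H(h)=\int h\log h,\qquad I(h)=\int\frac{|\nabla h|^2}h,\qquad K(h)=\int\jb v^{-3}h|\nabla^2\log h|^2,
\]
\[
D(h)=\frac12\iint h(v)h(w)\,a(v-w):\big(\nabla\log h(v)-\nabla\log h(w)\big)^{\otimes2}\,dv\,dw .
\]
The derivative of $I$ at $h$ in the direction $q$ is written $I'(h)q$. The Maxwellian with unit mass, mean $u$ and temperature $T$ is $\mu_{u,T}$. We denote by $u_h,T_h$ the mean and the temperature of $h$, and set $\mu_h=\mu_{u_h,T_h}$. The relative entropy is $H(h|\mu)=\int h\log(h/\mu)$.

We call $h\in\mathcal S$ \emph{regular} if $ce^{-\jb v}\le h\le Ce^{-\jb v}$ for some $c,C>0$. By interpolation, the derivatives of $\log h$ then grow more slowly than any exponential, so all integrations by parts below are legitimate. These two constants never enter our estimates. We denote by $\PP$ the set of regular probability densities for which $M_2$ and $H$ are at most a given constant. On $\PP$ we have $|u_h|\lesssim1$, $T_h\approx1$ and $I(h)\gtrsim1$.

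Constants in $\lesssim$ may depend on $\PP$, on exponents, and on bounds for the initial moments. They never depend on $\eps$ or $t$, except in proposition \ref{local} and in the proof of theorem \ref{cond}.

\subsection{The Landau System and Classical Solutions}

In terms of $G=G(t,V)$ the second equation in \eqref{sys} reads
\begin{equation}\label{ion}
\partial_tG=\eps Q(G)+\nabla\cdot\big(\eps^2A[f](\eps V)\nabla G-\eps\,b[f](\eps V)\,G\big).
\end{equation}

\begin{defn}
A solution on $[0,T)$ is a pair of probability densities $f,G\in C^1([0,T);\mathcal S)$ satisfying \eqref{sys}. It is regular if $f(t)$ and $G(t)$ are regular, locally uniformly in $t$.
\end{defn}

The total momentum $u_f+\eps^{-1}u_G$ is conserved. Replacing $(f,G)$ by $(f(\cdot+\eps p),G(\cdot+p))$ for a bounded vector $p$, we may and do assume that
\begin{equation}\label{frame}
u_G=-\eps u_f .
\end{equation}
Put $T_e=\frac13\int|v|^2f$ and $T_i=\frac13\int|V|^2G$. Then $T_e+T_i=2T_\infty$ is constant, and we set $\mu_\infty=\mu_{0,T_\infty}$. For a regular solution,
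\begin{equation}\label{entropy}
\frac d{dt}\big(H(f)+H(G)\big)=-\DD,\qquad \DD=D(f)+\eps D(G)+D_{ei},
\end{equation}
\[
D_{ei}=\iint f(v)G(V)\,a(v-\eps V):\big(\nabla\log f(v)-\eps\nabla\log G(V)\big)^{\otimes2}\,dv\,dV .
\]
The entropy is bounded below in terms of the energy. Hence $f(t),G(t)\in\PP$ for all $t$ and $\int\DD\,dt\lesssim1$, with constants depending only on the initial energy and entropy.

\subsection{Known and New Results}

We use two known results about one species. Part (ii) of the first is stated in \cite{CDH} for $u_h=0$, $T_h=1$, and extends to $\PP$ by translation and scaling.

\begin{thm}\label{des}
Let $h\in\PP$.

\textup{(i) (\cite{Des})} $\int\jb v^{-3}|\nabla\sqrt h|^2\lesssim1+D(h)$.

\textup{(ii) (\cite{CDH})} The field $e_h=\nabla\log h+(v-u_h)/T_h$ satisfies $\int\jb v^{-3}h|e_h|^2\lesssim M_5(h)D(h)$.
\end{thm}

\begin{thm}\label{gs}
\textup{(\cite{GS}; see \cite[Section 2]{Xu} for this form)} Let $h$ be a regular probability density, $F=h(v)h(w)$, $z=v-w$ and $x=|z|^{-3/2}z\times(\nabla\log h(v)-\nabla\log h(w))$. Then
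\[
I'(h)Q(h)=-\iint F|\nabla_{v,w}x|^2+\frac92\iint F\frac{|x|^2}{|z|^2},\qquad \iint F|\nabla_{v,w}x|^2\ge\frac{19}2\iint F\frac{|x|^2}{|z|^2}.
\]
\end{thm}

Our first result holds for every mass ratio and assumes nothing about the electrons.

\begin{thm}\label{cond}
Let $0<\eps\le1$ and let $(f,G)$ be a solution on $[0,T)$, $T<\infty$. If $\sup_{t<T}\|G(t)\|_{L^q}<\infty$ for some $q>2$, then the solution extends beyond $T$.
\end{thm}

The next theorem is the main one.

\begin{thm}\label{main}
There are universal numbers $s_0,N$ with the following property. For every $L$ there are $\eps_0,C>0$ such that, if $\eps\le\eps_0$ and $f_0,G_0\in\mathcal S$ are probability densities with
\begin{equation}\label{data}
\max\big\{H(f_0),\ \eps^2I(f_0),\ I(G_0),\ M_{s_0}(f_0),\ M_{s_0}(G_0)\big\}\le L,
\end{equation}
then \eqref{sys} has a unique solution on $[0,\infty)$ with these data. It satisfies
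\[
\sup_{t\ge0}\big(I(f)+I(G)\big)\le\eps^{-3},\qquad H(f|\mu_\infty)+H(G|\mu_\infty)\le Ct^{-1/20}\quad\text{for }t\ge\eps^{-N}.
\]
\end{thm}

Every pair of probability densities in $\mathcal S$ satisfies \eqref{data} for some $L$ independent of $\eps$. By the logarithmic Sobolev inequality, \eqref{data} also bounds $H(G_0)$.

\begin{thm}\label{spitzer}
In the setting of theorem \ref{main}, let $\theta_e,\theta_i$ solve
\[
\theta_i'=-\theta_e'=\frac43\sqrt{\frac2\pi}\;\frac{\theta_e-\theta_i}{\theta_e^{3/2}},\qquad \theta_e(0)=T_e(0),\quad\theta_i(0)=T_i(0).
\]
Then for all $t\ge0$,
\[
|T_e(t)-\theta_e(\eps^2t)|+|T_i(t)-\theta_i(\eps^2t)|+\eps^2\int_t^{t+\eps^{-2}}\big(\|f-\mu_{0,T_e}\|_1+\|G-\mu_{0,T_i}\|_1\big)\,dt'\le C\eps^{1/200}.
\]
\end{thm}

\section{Conditional Regularity}

\subsection{From the Entropy to Ellipticity and Moments}

For $v,\zeta\in\R^3$ put $|\zeta|_v^2=\jb v^{-3}(|\zeta|^2+|v\times\zeta|^2)$. The following form of the classical ellipticity estimate is convenient.

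\begin{lem}\label{ell}
There are $R_0,r_0>0$ such that for all $h\in\PP$, $v,\zeta,d\in\R^3$ and $\alpha\in\R$,
\[
\int_{|w|\le R_0,\ |v-w|\ge r_0}h(w)\,a(v-w)\zeta\cdot\zeta\,dw\gtrsim|\zeta|_v^2,\qquad \int_{|w|\le R_0}h(w)|\alpha w+d|^2\,dw\gtrsim\alpha^2+|d|^2 .
\]
\end{lem}

\begin{proof}
By the energy and entropy bounds we can choose $R_0,r_0$ so that $B_{R_0}$, minus the $r_0$-neighborhood of any line, has $h$-mass at least $\frac12$. Let $|\zeta|=1$ and remove the neighborhood of the line $v+\R\zeta$. On the remaining set $|(v-w)\times\zeta|\ge\max\{r_0,|v\times\zeta|-R_0\}$. Since $a(z)\zeta\cdot\zeta=|z|^{-3}|z\times\zeta|^2$, the first bound follows. For the second, with $\alpha\neq0$, use a line through $-d/\alpha$. On the remaining set $|\alpha w+d|\ge\max\{|\alpha|r_0,|d|-|\alpha|R_0\}$.
\end{proof}

\begin{lem}\label{self}
For $h\in\PP$ we have $I'(h)Q(h)\le-cK(h)+CI(h)$ and $I(h)^2\le3K(h)M_3(h)$.
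\end{lem}

\begin{proof}
Let $\phi=\log h$. Theorem \ref{gs} gives $I'(h)Q(h)\le-\frac12\iint F|\nabla_vx|^2$, and
\[
\partial_{v_j}x=|z|^{-3/2}z\times\nabla\partial_j\phi(v)+O\big(|z|^{-3/2}(|\nabla\phi(v)|+|\nabla\phi(w)|)\big).
\]
Restrict the integral to $|z|\ge r_0$ and apply lemma \ref{ell}. The second bound follows from $I(h)=-\int h\Delta\phi$.
\end{proof}

\begin{lem}\label{mom}
Let $s\ge6$ and $\Psi=\jb\cdot^s$. Every $h\in\PP$ satisfies
\begin{equation}\label{selfmom}
\int Q(h)\Psi\le C+CD(h)M_s(h),
\end{equation}
and every regular solution satisfies $M_s(f)+M_s(g)\lesssim\eps^{-2}+t$.
\end{lem}

\begin{proof}
We follow the splitting used for one species in \cite{CDH}. Let $h_1,h_2$ be probability densities with bounded second moments and let $k_1,k_2\in(0,1]$. Put
\[
W=k_1\nabla\log h_1(v)-k_2\nabla\log h_2(w),\qquad \Xi=\nabla\Psi(v)-\nabla\Psi(w),
\]
\[
J=-\iint h_1(v)h_2(w)\,a(v-w)W\cdot\Xi,\qquad D_{12}=\iint h_1(v)h_2(w)\,a(v-w)W\cdot W .
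\]
Split $a$ by a radial cutoff into a part supported in $|z|\le1$ and a part supported in $|z|\ge\frac12$. By Cauchy--Schwarz the first part contributes at most
\[
CD_{12}^{1/2}\Big(\iint_{|v-w|\le1}h_1h_2\jb v^{2s-4}\Big)^{1/2}\le D_{12}M_s(h_1)+CM_{s-4}(h_2).
\]
In the second part we integrate by parts. Since $a(z)z=0$, the cutoff is not differentiated, and the integrand is $h_1h_2$ times the cutoff times
\[
E=a(v-w):\big(k_1\nabla^2\Psi(v)+k_2\nabla^2\Psi(w)\big)+(k_1+k_2)\,b(v-w)\cdot\Xi .
\]
Note that $a(v):\nabla^2\Psi(v)=-b(v)\cdot\nabla\Psi(v)=2s\jb v^{s-2}/|v|$. For $|v|\ge2\jb w$ the cutoff equals $1$, and expanding $a$ and $b$ around $v$ gives
\[
E=-2sk_2\jb v^{s-2}/|v|+O(\jb v^{s-4}\jb w).
\]
The region $|w|\ge2\jb v$ is symmetric. Elsewhere $\jb v\approx\jb w$ and $|E|\lesssim\jb v^{s-4}\jb w^2$ on the support of the cutoff. Altogether,
\[
J\le-2s\big(k_2M_{s-3}(h_1)+k_1M_{s-3}(h_2)\big)+C\big(M_{s-4}(h_1)+M_{s-4}(h_2)\big)+D_{12}M_s(h_1).
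\]
The choice $h_1=h_2=h$, $k_1=k_2=1$ gives \eqref{selfmom}, because $M_{s-4}\le\eta M_{s-3}+C_\eta$ for every $\eta>0$.

Now let $m_s=M_s(f)+\eps^{-2}M_s(g)$. Then $m_s'=\frac12J_{ee}+J_{ei}+\frac12J_{ii}$, where $(h,k)=(f,1)$ for the electrons and $(h,k)=(g,\eps^2)$ for the ions. The three quantities $D_{12}$ are $2D(f)$, $D_{ei}$ and $2\eps D(G)$. The term $J_{ee}$ contains $-M_{s-3}(f)$ and the term $J_{ei}$ contains $-M_{s-3}(g)$, both with coefficients independent of $\eps$. Hence $m_s'\le C+C\DD m_s$. Since $m_s(0)\lesssim\eps^{-2}$, Gr\"onwall's lemma concludes the proof.
\end{proof}

By Jensen's inequality $M_s\le M_{js}^{1/j}$ for $j\ge1$. Thus for every $s$ and every $\eta>0$,
\begin{equation}\label{slow}
M_s(f)+M_s(g)\lesssim(\eps^{-2}+t)^\eta .
\end{equation}
This controls the ions only on the velocity scale of the electrons. For $G$ it gives no more than $M_s(G)\le\eps^{-s}M_s(g)$.

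The local theory is the same as for one species. We include the argument.

\begin{prop}\label{local}
Fix $\eps$ and probability densities $f_0,G_0\in\mathcal S$.

\textup{(i)} There is a unique maximal solution, defined on $[0,T_*)$.

\textup{(ii)} If $T_*<\infty$, then $\|f\|_3+\|G\|_3$ or some moment is unbounded on $[0,T_*)$.

\textup{(iii)} For $T<T_*$ the solution is a limit in $C([0,T];\mathcal S)$ of regular solutions whose initial Fisher informations converge to those of $f_0$ and $G_0$.
\end{prop}

\begin{proof}
Each equation in \eqref{sys} has the form $\partial_th=\nabla\cdot(A[p]\nabla h-b[q]h)$, where $p$ and $q$ are positive multiples of $f+g$ and $f+\eps^2g$. Consider this as a linear equation. Suppose that $A[p]\ge c\jb v^{-3}$ and that $p,q$ are bounded in $L^1\cap H^{n-1}$, $n\ge1$. Then $A[p]$ is bounded. The field $E=(\nabla A[p],b[q])$ is bounded in $L^6$, and $\nabla E$ is bounded in $H^{n-1}$. Differentiate $n$ times and test with $\jb v^{2m}\partial^nh$. The commutator terms in the flux have the form $\partial^jE\,\partial^{n-j}h$. We estimate them in $L^6\times L^3$ if $j=0$, and in $L^2\times L^\infty$ otherwise. This gives, for every $\eta>0$ and some $m'$,
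\[
\frac d{dt}\|\nabla^nh\|^2_{L^2_m}+c\|\nabla^{n+1}h\|^2_{L^2_{m-3/2}}\le C\|h\|^2_{H^{n+3/4}_{m+3/2}}\le\eta\|h\|^2_{H^{n+1}_{m-3/2}}+C_\eta\|h\|^2_{L^2_{m'}} .
\]
By induction on $n$, ellipticity and bounds in all the spaces $L^2_m$ imply bounds in $\mathcal S$. Bounds in $L^3$ and on all moments provide both, so (ii) follows once (i) is known.

In nondivergence form the coefficients of the linear equation are bounded in terms of $\|\jb v^6(p+q)\|_\infty$. The maximum principle therefore propagates nonnegativity and the norms $\|\jb v^mh\|_\infty$, while the mass is conserved. With the estimate above, Schauder's fixed point theorem gives a solution for a time depending only on $\|\jb v^6(f_0+g_0)\|_\infty$.

The difference of two solutions obeys a linear Gr\"onwall inequality in $L^2_2$, because $\|A[h]\|_\infty+\|b[h]\|_6\lesssim\|h\|_{L^2_2}$. This gives uniqueness and, by interpolation, continuous dependence in $\mathcal S$.

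For (iii), replace each datum $h_0$ by a normalization of $\chi(v/n)^2h_0+n^{-1}e^{-\jb v}$, where $\chi$ is a cutoff. The barriers $e^{\pm Ct}e^{-\jb v}$ show that regular data give regular solutions.
\end{proof}

From now on we prove a priori bounds for regular solutions only. By (iii) they pass to all solutions. In particular, by lemma \ref{mom} and Sobolev's inequality, a solution continues as long as $I(f)+I(G)$ is bounded.

\subsection{From the Ions to the Electrons, and Back}

We use two identities for a positive, decaying function $h=e^\phi$. Since $I'(h)q=-\int q(2\Delta\phi+|\nabla\phi|^2)$, for any vector field $B$ we have
\begin{equation}\label{drift}
I'(h)\big[-\nabla\cdot(hB)\big]=2\int h\,\partial_kB_i\,\partial_{ik}\phi .
\end{equation}
Next, write $h|\nabla\phi|^4=|\nabla\phi|^2\nabla\phi\cdot\nabla h$ and integrate by parts. Young's inequality gives
\begin{equation}\label{bernis}
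\int\jb v^{-3}h|\nabla\phi|^4\lesssim\int\jb v^{-3}h\big(|\nabla^2\phi|^2+|\nabla\phi|^2\big).
\end{equation}

The next lemma is the key to step 1. It contains no small parameter, and it bounds the production of Fisher information by the degenerate Dirichlet form of the same operator.

\begin{lem}\label{linear}
Let $G\in\PP$ and $\lambda=1+\|\jb V^3G\|_2^4$. If $h$ is a dilate of a regular function, then
\[
I'(h)\big[\nabla\cdot(A[G]\nabla h)\big]\le C\lambda\int\frac{A[G]\nabla h\cdot\nabla h}h .
\]
\end{lem}

\begin{proof}
Write $A=A[G]$, $\phi=\log h$, and
\[
\mathcal A=\sum_k\int h\,|\nabla\partial_k\phi|_V^2\,dV,\qquad \mathcal B=\int h\,|\nabla\phi|_V^2\,dV .
\]
By \eqref{drift} with $B=-A\nabla\phi$ and by lemma \ref{ell}, the left side is at most
\[
-c\mathcal A+2\sum_k\int h\,|\partial_kA\,\nabla\phi\cdot\nabla\partial_k\phi| .
\]
We claim that for all $\zeta,\zeta'\in\R^3$,
\begin{equation}\label{dA}
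|\partial_kA(V)\zeta\cdot\zeta'|\lesssim|\zeta|_V|\zeta'|_V+\omega(V)\jb V^{-3}|\zeta||\zeta'|,\qquad \omega=|\cdot|^{-2}\star(\jb\cdot^3G).
\end{equation}
In the convolution defining $\partial_kA$, the region $\jb W\ge\jb V/4$ is bounded by the second term. In the complementary region $z=V-W$ satisfies $|z|\approx\jb V$ and
\[
|z\times\zeta|+|\zeta|\lesssim\jb W\jb V^{3/2}|\zeta|_V .
\]
Differentiating $a(z)\zeta\cdot\zeta'=|z|^{-3}(z\times\zeta)\cdot(z\times\zeta')$ then gives $|\partial_ka(z)\zeta\cdot\zeta'|\lesssim\jb W^2|\zeta|_V|\zeta'|_V$. Integrating against $G(W)$ proves \eqref{dA}.

The first term in \eqref{dA} contributes at most $C(\mathcal A\mathcal B)^{1/2}$. For the second, let $y=\jb V^{-3/2}\sqrt h\,\nabla\phi$. Then $\|y\|_2^2\le\mathcal B$, and $\|\nabla y\|_2^2\lesssim\mathcal A+\mathcal B$ by \eqref{bernis}. So this term contributes at most
\[
C\mathcal A^{1/2}\|\omega\|_6\|y\|_3\lesssim\|\omega\|_6\,\mathcal B^{1/4}(\mathcal A+\mathcal B)^{3/4}.
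\]
The Hardy--Littlewood--Sobolev inequality gives $\|\omega\|_6\lesssim\|\jb V^3G\|_2$. By Young's inequality the total is at most $C\lambda\mathcal B$, and $\mathcal B\lesssim\int hA\nabla\phi\cdot\nabla\phi$ by lemma \ref{ell}.
\end{proof}

H\"older's and Sobolev's inequalities give
\begin{equation}\label{lambda}
\lambda\le1+\|G\|_3^3M_{12}(G)\lesssim I(G)^3M_{12}(G).
\end{equation}
The electrons act on the ions through the quantity
\[
\NN=\|\jb v^3f\|_\infty+\|\nabla f\|_6+\|\nabla\sqrt f\|_4^2+I(f)\gtrsim1 .
\]
We also put $Y=1+K(f)$.

\begin{lem}\label{interp}
There is a universal $s_1\ge12$ such that, with $\mm=M_{s_1}(f)+M_{s_1}(G)$,
\[
\NN\lesssim\mm\,(1+\DD)^{1/5}Y^{4/5},\qquad \NN\lesssim\mm\,Y^{9/10}.
\]
\end{lem}

\begin{proof}
Let $\psi=\sqrt f$ and $Z=\|\psi\|^2_{H^1_{-3/2}}\gtrsim1$. Theorem \ref{des}(i) gives $Z\lesssim1+\DD$. By \eqref{bernis} we have $\|\psi\|^2_{H^2_{-3/2}}\lesssim K(f)+Z$. Since $Z\lesssim\|\psi\|_{H^2_{-3/2}}$, it follows that
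\[
\|\psi\|^2_{H^2_{-3/2}}\lesssim Y,\qquad Z\lesssim Y^{1/2}.
\]
Thus $\|\psi\|^2_{H^\sigma_{-3/2}}\lesssim Z^{2-\sigma}Y^{\sigma-1}$ for $1\le\sigma\le2$. We use this with $\sigma=8/5$ and $\sigma=9/5$, and interpolate with $\|\psi\|^2_{L^2_{s_1/2}}=M_{s_1}(f)$ to restore the weights. For $s_1$ large,
\[
\|\jb v^{3/2}\psi\|_\infty^2\lesssim\|\psi\|^2_{H^{31/20}_{3/2}}\lesssim\mm Z^{2/5}Y^{3/5},\qquad
\|\nabla\psi\|_2^2+\|\nabla\psi\|_4^2\lesssim\|\psi\|^2_{H^{7/4}}\lesssim\mm Z^{1/5}Y^{4/5}.
\]
Finally $\|\nabla f\|_6\le2\|\jb v^{3/2}\psi\|_\infty\|\jb v^{-3/2}\nabla\psi\|_6\lesssim\mm Z^{1/5}Y^{4/5}$. Hence $\NN\lesssim\mm Z^{1/5}Y^{4/5}$, and the two bounds on $Z$ finish the proof.
\end{proof}

\begin{prop}\label{ineq}
Every regular solution satisfies
\begin{align}
\frac d{dt}I(f)+I(f)+cY&\le C(\mm\lambda)^{10}\big(1+\eps^{-2}\DD\big),\label{elec}\\
\frac d{dt}I(G)+\eps I(G)&\le C\eps^2\NN I(G)+C\eps\mm .\label{ions}
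\end{align}
\end{prop}

\begin{proof}
\emph{Electrons.} We have $A[g](\eps V)=\eps^{-1}A[G](V)$. Lemma \ref{linear} applied to $h(V)=f(\eps V)$ therefore gives
\[
I'(f)\big[\nabla\cdot(A[g]\nabla f)\big]\le C\eps^{-2}\lambda\int\frac{A[g]\nabla f\cdot\nabla f}f .
\]
Expand the square in $D_{ei}$ and use $\iint a(v-w)\nabla f(v)\cdot\nabla g(w)=8\pi\int fg$. This yields
\[
\int\frac{A[g]\nabla f\cdot\nabla f}f\le D_{ei}+16\pi\eps^2\int fg\le\DD+16\pi\eps^2\NN .
\]
For the friction term note that $\|\nabla b[g]\|_2=8\pi\|g\|_2=8\pi\eps^{-3/2}\|G\|_2$. By \eqref{drift} it contributes at most
\[
2\eps^2K(f)^{1/2}\|\jb v^3f\|_\infty^{1/2}\|\nabla b[g]\|_2\le\eta K(f)+C_\eta\eps\lambda\NN .
\]
Together with lemma \ref{self} and $I(f)\le\NN$ we get
\[
\frac d{dt}I(f)+I(f)+cY\le C\lambda\eps^{-2}\DD+C\lambda\NN .
\]
Now \eqref{elec} follows from $\NN\lesssim\mm Y^{9/10}$ and Young's inequality.

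\emph{Ions.} By lemma \ref{self},
\[
\eps I'(G)Q(G)\le-c\eps I(G)^2/M_3(G)+C\eps I(G)\le-\eps I(G)+C\eps\mm .
\]
Let $\Phi=\log G$, and evaluate all electron coefficients at $\eps V$. By \eqref{drift} the diffusion in \eqref{ion} contributes
\[
-2\eps^2\sum_k\int G\,A[f]\nabla\partial_k\Phi\cdot\nabla\partial_k\Phi-2\eps^3\sum_k\int G\,A[\partial_kf]\nabla\Phi\cdot\nabla\partial_k\Phi .
\]
Cauchy--Schwarz in the convolution gives
\[
|A[\partial_kf]\zeta\cdot\zeta'|^2\le\big(A[|\partial_kf|^2/f]\zeta\cdot\zeta\big)\big(A[f]\zeta'\cdot\zeta'\big).
\]
So the contribution is at most $C\eps^4\|A[|\nabla\sqrt f|^2]\|_\infty I(G)\lesssim\eps^4\NN I(G)$.

For the drift we use $G\nabla^2\Phi=\nabla^2G-G\nabla\Phi\otimes\nabla\Phi$ and $\nabla\cdot b[f]=-8\pi f$. It contributes
\[
-2\eps^2\int G\,\nabla b[f]:\nabla\Phi\otimes\nabla\Phi+16\pi\eps^3\int(\nabla f)(\eps V)\cdot\nabla G .
\]
Here $\|\nabla b[f]\|_\infty\lesssim\|\nabla f\|_6+\|\nabla f\|_1\lesssim\NN$. The last integral is at most $\eps^{-1/2}\|\nabla f\|_6\|\nabla G\|_{6/5}$, and $\|\nabla G\|_{6/5}\le\|G\|_{3/2}^{1/2}I(G)^{1/2}\lesssim I(G)$. This proves \eqref{ions}.
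\end{proof}

\noindent\textit{Proof of theorem \ref{cond}.} By lemma \ref{mom} all moments are bounded on $[0,T)$. Interpolating with the $L^q$ bound, we see that $\lambda$ is bounded. By \eqref{elec}, $I(f)$ is bounded and $Y\in L^1(0,T)$. Then $\NN\in L^1(0,T)$, and \eqref{ions} bounds $I(G)$. These bounds are obtained for the approximations of proposition \ref{local}(iii) on $[0,T']$, with constants independent of $T'<T$. So they hold for $(f,G)$, and the solution continues. \hfill$\square$

\section{From Conditional to Global Regularity}

In this section and the next, $(f,G)$ is a regular solution satisfying \eqref{frame} and \eqref{data}, and constants may depend on $L$. We write $u=u_f$. Only finitely many moments of the data are used, and this determines $s_0$.

\begin{lem}\label{close}
For $h\in\PP$ we have $H(h|\mu_h)\lesssim M_5(h)D(h)^{1/19}$. Moreover,
\begin{align}
|u|^2&\lesssim\eps^2+M_5(f)\DD,\label{u}\\
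|u|^2+\eps^2|T_f-T_G|^2&\lesssim\big(M_5(f)+M_5(G)\big)\DD .\label{T}
\end{align}
\end{lem}

\begin{proof}
Since $H(h|\mu_h)\lesssim1$, we may assume that $D(h)\le1$. Let $R\ge1$. The Gaussian logarithmic Sobolev inequality on the convex set $B_R$ (see \cite{BGL}) and theorem \ref{des}(ii) give
\[
\int_{B_R}h\log\frac h{\mu_h}\le C\int_{B_R}h|e_h|^2-\log\mu_h(B_R)\lesssim R^3M_5(h)D(h)+R^{-2}.
\]
Outside $B_R$ we use $h\log(h/\mu_h)\lesssim h^{4/3}+\jb v^2h$. By H\"older's inequality, Sobolev's inequality and theorem \ref{des}(i),
\[
\int_{|v|>R}h^{4/3}\le\|\jb v^{-3}h\|_3^{1/2}\Big(\int_{|v|>R}\jb v^{9/5}h\Big)^{5/6}\lesssim R^{-1/6}.
\]
Hence $H(h|\mu_h)\lesssim M_5(h)(R^3D(h)+R^{-1/6})$. Choose $R=D(h)^{-6/19}$.

Next, restrict the integral defining $D_{ei}$ to $|v|,|V|\le R_0$ and $|v-\eps V|\ge r_0$. There $a=a(v-\eps V)$ is bounded, and $av=\eps aV$. Therefore
\[
a\big(\nabla\log f-\eps\nabla\log G\big)=a\Big(\frac{u-\eps V}{T_f}+e_f-\eps\nabla\log G\Big).
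\]
Lemma \ref{ell}, applied in the variable $v$, and theorem \ref{des} give
\[
|u|^2\lesssim D_{ei}+\eps^2+M_5(f)D(f)+\eps^2(1+D(G)),
\]
which implies \eqref{u}. If we also write $\nabla\log G=e_G-(V-u_G)/T_G$ and use \eqref{frame}, the same argument gives
\[
\int_{B_{R_0}}G\,\Big|\eps\Big(\frac1{T_G}-\frac1{T_f}\Big)V+\Big(\frac1{T_f}+\frac{\eps^2}{T_G}\Big)u\Big|^2\lesssim D_{ei}+M_5(f)D(f)+\eps^2M_5(G)D(G).
\]
The second bound in lemma \ref{ell} now yields \eqref{T}.
\end{proof}

\begin{lem}\label{decay}
There is a universal $N$ such that $H(f|\mu_\infty)+H(G|\mu_\infty)\lesssim t^{-1/20}$ for $\eps^{-N}\le t<T_*$.
\end{lem}

\begin{proof}
Call the left side $\mathcal H(t)$. By conservation of energy it differs from $H(f)+H(G)$ by a constant, so it decreases. For $h=f,G$ we have
\[
H(h|\mu_\infty)=H(h|\mu_h)+H(\mu_h|\mu_\infty),\qquad H(\mu_h|\mu_\infty)\lesssim|u|^2+|T_f-T_G|^2 .
\]
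Since $\mathcal H\lesssim1$, lemma \ref{close} gives $\mathcal H\lesssim\eps^{-2}(M_5(f)+M_5(G))\DD^{1/19}$. There is $t'\in[t/2,t]$ with $\DD(t')\lesssim1/t$. For $t\ge\eps^{-2}$, \eqref{slow} then gives
\[
\mathcal H(t)\le\mathcal H(t')\lesssim\eps^{-7}t^{1/800-1/19}.
\]
It suffices to take $N=5600$.
\end{proof}

We can now control the ions on their own velocity scale.

\begin{prop}\label{unif}
For every $\sigma\ge1$ and $\delta>0$ we have $\sup_{t<T_*}\big(M_\sigma(f)+M_\sigma(G)\big)\lesssim\eps^{-\delta}$.
\end{prop}

\begin{proof}
\emph{Late times.} Let $N'=\max\{N,160\sigma\}$ and $t\ge\eps^{-N'}$. By \eqref{slow}, $M_{2\sigma}(f)+M_{2\sigma}(G)\lesssim\eps^{-2\sigma}t^{1/80}\le t^{1/40}$. By lemma \ref{decay} and Pinsker's inequality, $\|h-\mu_\infty\|_1\lesssim t^{-1/40}$ for $h=f,G$. Hence
\[
M_\sigma(h)\le M_\sigma(\mu_\infty)+\|h-\mu_\infty\|_1^{1/2}\big(M_{2\sigma}(h)+M_{2\sigma}(\mu_\infty)\big)^{1/2}\lesssim1 .
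\]

\emph{The force at early times.} Let $t\le\eps^{-N'}$ and $R=\eps^{-\delta/(14\sigma)}$. By \eqref{slow}, every fixed moment of $f$ and of $g$ is $\lesssim R$. It remains to treat $G$. Hardy's inequality and theorem \ref{des}(i) give
\begin{equation}\label{hardy}
P(w):=\int\frac{\jb v^3f(v)}{|v-w|^2}\,dv\lesssim M_3(f)+\jb w^6(1+\DD),
\end{equation}
and we have $|A[f]|\lesssim P^{1/2}$ and $|b[f]|\lesssim P$. Now $b[f]=a\star\nabla f$ and $a(w-v)v=a(w-v)w$, so
\[
b[f](w)=-\frac1{T_f}A[f](w)(w-u)+\int a(w-v)f(v)e_f(v)\,dv .
\]
By theorem \ref{des}(ii) the last integral is $\lesssim(M_5(f)\DD P(w))^{1/2}$. Using \eqref{u} and lemma \ref{ell}, we obtain for $|\eps V|\le R$
\begin{equation}\label{force}
b[f](\eps V)\cdot V\le-c\eps R^{-3}|V|^2+CR^4|V|\big(\eps+\DD^{1/2}+\DD\big).
\end{equation}

\emph{The moments at early times.} Let $s\ge\max\{6,\sigma,2N'\sigma/\delta\}$ and $\Psi=\jb V^s$. By \eqref{ion} and \eqref{selfmom},
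\[
\frac d{dt}M_s(G)\le C+C\DD M_s(G)+\int G\Lambda,\qquad \Lambda=\eps^2A[f](\eps V):\nabla^2\Psi+\eps(1+\eps^2)b[f](\eps V)\cdot\nabla\Psi .
\]
For $|\eps V|\le R$, \eqref{hardy}, \eqref{force} and Young's inequality give
\[
\Lambda\le\jb V^{s-2}\big(-c\eps^2R^{-3}|V|^2+CR^{11}(\eps^2+\DD)\big)\le C\DD\jb V^s+CR^{7s}(1+\DD).
\]
By \eqref{hardy}, the region $|\eps V|>R$ contributes at most
\[
CR(1+\DD)\,\eps^{-s}R^{-n}M_{s+6+n}(g)
\]
for every $n$. For $n$ large this is $\lesssim1+\DD$. Gr\"onwall's lemma now gives $M_s(G)\lesssim R^{7s}\eps^{-N'}$. Therefore
\[
M_\sigma(G)\le M_s(G)^{\sigma/s}\lesssim R^{7\sigma}\eps^{-N'\sigma/s}\le\eps^{-\delta}.\qedhere
\]
\end{proof}

\noindent\textit{Proof of theorem \ref{main}.} Fix $\delta=10^{-6}$. By proposition \ref{unif}, $\mm\lesssim\eps^{-\delta}$ on $[0,T_*)$. Let $\eps$ be so small that $I(G_0)<\eps^{-2\delta}$, and let $[0,T')$ be the largest subinterval of $[0,T_*)$ on which
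\begin{equation}\label{boot}
I(G)\le\eps^{-2\delta}.
\end{equation}
On this interval $\mm\lambda\lesssim\eps^{-8\delta}$ by \eqref{lambda}. Since $\int\DD\,dt\lesssim1$ and $I(f_0)\le L\eps^{-2}$, inequality \eqref{elec} gives
\begin{equation}\label{ebound}
I(f)\lesssim\eps^{-2-80\delta},\qquad \int_JY\,dt\lesssim\eps^{-2-80\delta}
\end{equation}
for every interval $J\subset[0,T')$ of length at most $\eps^{-2}$. If $J$ has length at most $\eps^{-1}$, lemma \ref{interp} and H\"older's inequality yield
\[
\eps^2\int_J\NN\,dt\lesssim\eps^{2-\delta}\Big(\int_J(1+\DD)\,dt\Big)^{1/5}\Big(\int_JY\,dt\Big)^{4/5}\lesssim\eps^{1/5-65\delta}.
\]
Let $C$ be the constant in \eqref{ions}. For small $\eps$ it follows that
\[
C\eps^2\int_{t_1}^{t_2}\NN\,dt\le\tfrac14\big(1+\eps(t_2-t_1)\big),\qquad 0\le t_1<t_2<T'.
\]
Integrating \eqref{ions}, we get
\[
I(G(t))\le2I(G_0)+2C\eps\int_0^te^{-\frac34\eps(t-t')}\mm(t')\,dt'\lesssim\eps^{-\delta}.
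\]
For $\eps\le\eps_0(L)$ this is a strict improvement of \eqref{boot}, so $T'=T_*$. Thus $I(f)+I(G)\le\eps^{-3}$ on $[0,T_*)$. By proposition \ref{local}(iii) the same bound holds for general data in $\mathcal S$. Proposition \ref{local}(ii) then gives $T_*=\infty$. The convergence to equilibrium is lemma \ref{decay}. \hfill$\square$

\section{From Global Regularity to the Landau--Spitzer Law}

\noindent\textit{Proof of theorem \ref{spitzer}.} We keep $\delta=10^{-6}$. Write $\overline X$ for the mean of $X$ over an arbitrary time interval of length $\eps^{-2}$. By \eqref{entropy} and \eqref{ebound},
\[
\overline\DD\lesssim\eps^2,\qquad \overline Y\lesssim\eps^{-80\delta}.
\]
Let $\mu=\mu_{0,T_e}$ and $\varrho=\|f-\mu\|_1+|u|\lesssim1$. Lemma \ref{close} and Pinsker's inequality give
\[
\varrho\lesssim\eps+\mm\,\DD^{1/38},\qquad \|G-\mu_{0,T_i}\|_1\lesssim\eps+\mm\,(\DD/\eps)^{1/38}.
\]
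By Jensen's inequality the means of these two quantities are $\lesssim\eps^{1/19-\delta}$ and $\lesssim\eps^{1/38-\delta}$ respectively. This bounds the integral term in the theorem.

Next test \eqref{ion} with $|V|^2$. Write $b[f](\eps V)=b[f](0)+\eps\int_0^1\nabla b[f](\vartheta\eps V)V\,d\vartheta$ and use \eqref{frame}. In the time variable $\tau=\eps^2t$ we obtain
\[
3\frac{dT_i}{d\tau}=2\int G\,\mathrm{tr}A[f](\eps V)\,dV+2(1+\eps^2)\Big(\int\!\!\int_0^1G\,\nabla b[f](\vartheta\eps V)V\cdot V\,d\vartheta\,dV-u\cdot b[f](0)\Big).
\]
Splitting the kernels smoothly at a radius $r\lesssim1$ gives, for any $h$,
\[
\|A[h]\|_\infty+\|\nabla b[h]\|_\infty\lesssim r^{1/2}\big(\|h\|_\infty+\|\nabla h\|_6\big)+r^{-3}\|h\|_1 .
\]
With $h=f-\mu$ and $r=\varrho^{2/7}$ the right side is $\lesssim\varrho^{1/7}\NN$. Also $|u\cdot b[f](0)|\lesssim\varrho\NN$. The functions $A[\mu]$ and $\nabla b[\mu]$ are Lipschitz, and
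\[
\mathrm{tr}A[\mu](0)=2\sqrt{\frac2{\pi T_e}},\qquad \nabla b[\mu](0)=-\frac{8\pi}3(2\pi T_e)^{-3/2}\,\mathrm{Id}.
\]
With $\kappa=\frac43\sqrt{2/\pi}$ and $T_e=2T_\infty-T_i$, we conclude that
\[
\frac{dT_i}{d\tau}=F(T_i)+\mathcal E,\qquad F(y)=\frac{2\kappa(T_\infty-y)}{(2T_\infty-y)^{3/2}},\qquad |\mathcal E|\lesssim\mm\,(\eps+\varrho^{1/7})\,\NN .
\]
By H\"older's inequality, the bound $\varrho\lesssim1$ and the second estimate of lemma \ref{interp},
\[
\overline{|\mathcal E|}\lesssim\eps^{-2\delta}\big(\eps+\overline\varrho^{\,1/10}\big)\,\overline Y^{\,9/10}\lesssim\eps^{1/190-75\delta}\le\eps^{1/200}.
\]
Finally $\theta_i'=F(\theta_i)$, and on $(0,2T_\infty)$ we have
\[
F'(y)=-\kappa(T_\infty+y)(2T_\infty-y)^{-5/2}\le-c .
\]
Hence $\frac d{d\tau}|T_i-\theta_i|\le-c|T_i-\theta_i|+|\mathcal E|$. The integral of $|\mathcal E|$ over every unit interval in $\tau$ is $\lesssim\eps^{1/200}$, so $|T_i-\theta_i|\lesssim\eps^{1/200}$ for all time. Conservation of energy gives the same bound for $T_e-\theta_e$. \hfill$\square$

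\end{document}
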